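\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\nn}{\mathbf n}
\newcommand{\Ge}{\Gamma_{\mathrm e}}
\newcommand{\Gi}{\Gamma_{\mathrm i}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\hh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\allowdisplaybreaks[2]
\title[Steady Boltzmann flow past an obstacle]{Steady Boltzmann Flow Past an
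Obstacle at Arbitrary Mach Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct stationary solutions of the hard-sphere Boltzmann equation
outside a bounded obstacle in $\R^3$ which approach a given Maxwellian at
infinity. There is no restriction on the free-stream velocity, on the size
of the obstacle, or on the size of the distribution that it emits, and the
collision kernel is not truncated. The proof rests on a Sobolev-type
inequality in which entropy dissipation controls the distance to the
free-stream Maxwellian in $L^6_x$. Its constant is independent of the
domain and of any pointwise bound on the solution. We also treat convex
bodies which reflect diffusely any fraction $\alpha<1$ of the incident
molecules. The solutions are mild and renormalized, with locally finite
energy and finite total dissipation.
\end{abstract}
\maketitle
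\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the steady Boltzmann equation in the exterior
$\Omega=\R^3\setminus\overline\OO$ of a bounded obstacle $\OO$:
\begin{equation}\label{eq:BE}
 v\cdot\nabla_xF=Q(F,F)\quad\text{in }\Omega\times\R^3,\qquad
 F(x,\cdot)\to M\quad\text{as }|x|\to\infty.
\end{equation}
The free stream is the Maxwellian
\[
 M(v)=(2\pi)^{-3/2}e^{-|v-U|^2/2},\qquad U\in\R^3,
\]
whose Mach number is $\sqrt{3/5}\,|U|$. Other densities and temperatures
reduce to this case by scaling.

The molecules are hard spheres. With $w=v-v_*$ and
\[
 v'=\frac{v+v_*}2+\frac{|w|}2\sigma,\qquad
 v_*'=\frac{v+v_*}2-\frac{|w|}2\sigma,\qquad\sigma\in\Sph^2,
\]
we have $Q=Q^+-Q^-$, where
\[
 Q^+(f,f)=\iint|w|f'f_*'\,d\sigma\,dv_*,\qquad
 Q^-(f,f)=\nu[f]f,\qquad \nu[f]=\int|w|f_*\,dv_*.
\]
The measure $d\sigma$ has total mass one. The entropy dissipation is
\[
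 D(f)=\frac14\int\dd(v)\,dv,\qquad
 \dd(v)=\iint|w|\,\Psi(f'f_*',ff_*)\,d\sigma\,dv_*,
\]
with $\Psi(a,b)=(a-b)\log(a/b)$ and $\Psi(0,0)=0$. The relative entropy
density is $\Phi(a\mid b)=a\log(a/b)-a+b$.

Let $\nn$ be the unit normal of $\partial\OO$ pointing into the gas. We
denote by $\Ge$ and $\Gi$ the parts of $\partial\OO\times\R^3$ on which
$v\cdot\nn>0$ and $v\cdot\nn<0$. They carry the emitted and the incident
molecules, and are equipped with $d\lambda=|v\cdot\nn|\,dS\,dv$. Our first
boundary condition is
\begin{equation}\label{eq:BC}
 F=F_w\quad\text{on }\Ge.
\end{equation}
Thus the body absorbs the incident molecules and emits a given
distribution. When $F_w$ is a Maxwellian, this is the complete
condensation condition of rarefied gas dynamics \cite{So07}. Formally, the
$H$-theorem gives
\begin{equation}\label{eq:formal}
 \int_\Omega D(F)\,dx+\int_{\Gi}\Phi(F\mid M)\,d\lambda
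 \le\int_{\Ge}\Phi(F_w\mid M)\,d\lambda=:\HH.
\end{equation}
We write $\av v=(1+|v|^2)^{1/2}$ and $L^1_k=L^1(\av v^kdv)$, and $B_R$ is
the ball of radius $R$ centered at the origin.

For incompressible viscous fluids, the existence of steady flow past a
three-dimensional body at any Reynolds number goes back to Leray
\cite{Le33}. He solved the problem in expanding bounded domains with a
uniform bound on the Dirichlet integral. In three dimensions this bound
keeps the velocity close to its prescribed value at infinity.

The corresponding theory for the Boltzmann equation is perturbative. Ukai
and Asano \cite{UA83,UA86} proved existence and stability of flow past an
obstacle for small $|U|$. Esposito, Guo, and Marra \cite{EGM18} constructed
slow flows with diffuse reflection and derived their Navier--Stokes limit.
Steady solutions near a Maxwellian in bounded domains were obtained in
\cite{EGKM13,EGKM18,DHWZ19}. To our knowledge, no existence theorem has
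been available for a general body once $U$ is not small. In particular
this leaves out supersonic flow, where a bow shock is expected.

For large data, the evolution problem has the renormalized solutions of
DiPerna and Lions \cite{DL89}. Their construction uses bounds on the mass,
energy, and entropy in the volume, none of which appears in
\eqref{eq:formal}. Arkeryd and Nouri used the dissipation as a substitute.
They obtained large steady solutions in a slab \cite{AN98}, and in bounded
strictly convex domains after removing collisions at small velocities
\cite{AN02}; see also the discussion in \cite{DHWZ19}. In a bounded domain,
the fluxes through the boundary control the energy. In an exterior problem
the fluxes through an artificial outer boundary diverge with its radius.
One must then recover both the local bounds and the condition at infinity
from \eqref{eq:formal}.

Our starting point is the recent work of Lee \cite{Lee26} on relaxation to
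equilibrium on the torus, which removes the smoothness assumptions of
Desvillettes and Villani \cite{DV05}. There the entropy estimates are used
twice. They bound the distance of $\log F$ from the collision invariants,
and they bound the transport derivative of $\log F$. An inequality for the
transport operator then bounds the distance to the global Maxwellian. This
is done for solutions lying between a Gaussian lower bound and a weighted
upper bound.

We use the same scheme to make the dissipation play the role of Leray's
Dirichlet integral. Two changes are needed. The transport inequality must
be of Sobolev type, with a constant independent of the domain, and no
pointwise bounds can be assumed. We therefore replace $\log F$ by a
function $\gamma(F,v)\ge0$ which vanishes to fourth order at $F=M$ and has
slope one for large $F$. Put
\[
 W=\Bigl(\det\int v\otimes v\,\gamma(F,v)\,dv\Bigr)^{1/2}.
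\]
Serre's compensated integrability \cite{Se18} gives, up to boundary terms,
\begin{equation}\label{eq:intro1}
 \int W\,dx\le C\Bigl(\int\Bigl|\int v\,\gamma'(F,v)\,Q(F,F)\,dv\Bigr|\,dx
 \Bigr)^{3/2}.
\end{equation}
Our main estimate holds for every velocity distribution:
\begin{equation}\label{eq:intro2}
 \Bigl|\int v\,\gamma'(F,v)\,Q(F,F)\,dv\Bigr|\le C\bigl(D+\sqrt{DW}\bigr).
\end{equation}
Together they bound $\int W$ in terms of $\HH$, because
$\frac32\cdot\frac12<1$. Near equilibrium, $W+D$ controls the sixth power
of the distance to $M$. Far from equilibrium, $W$ controls the pressure to
the power $3/2$, which is enough to pass to the limit in the collision
term.

Several ingredients have earlier forms. The fourth power is the one used
to deduce the $L^2$ Sobolev inequality from the $L^1$ inequality, and $L^6$
bounds for the linearized steady equation appear in \cite{EGKM18,EGM18}.
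The cancellation in a truncated momentum balance is that of the
conservation defects of Golse and Saint-Raymond \cite{GSR04}. The use of
dissipation to exclude concentration comes from \cite{AN98,AN02}, and the
use of the gain term to obtain strong convergence comes from Lions
\cite{Li94}.

The results are stated in Section~\ref{sec:main}. Inequalities
\eqref{eq:intro1} and \eqref{eq:intro2} are proved in
Sections~\ref{sec:transport} and~\ref{sec:control}.
Section~\ref{sec:boltzmann} constructs the solutions, and
Section~\ref{sec:application} treats partial reflection. The bounds on the
collision rate that replace pointwise assumptions are proved in
Appendix~\ref{sec:aux}.

\section{Main results}\label{sec:main}

\begin{assumption}\label{ass}
The obstacle $\OO$ is a bounded open set with Lipschitz boundary. The
function $F_w\ge0$ is measurable, and the quantity $\HH$ in
\eqref{eq:formal} is finite.
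\end{assumption}

This allows $F_w=0$, as well as Maxwellians of any density and
temperature. Unless stated otherwise, $C$ and $c$ denote positive
constants depending only on $U$.

A \emph{characteristic} of an open set is a maximal interval of a line
$t\mapsto(x+tv,v)$ on which $x+tv$ stays in that set. By the area formula,
almost every line meets a compact Lipschitz boundary transversally and
finitely often, and Green's formula holds for functions which are
absolutely continuous along characteristics.

We call a measurable $F\ge0$ a \emph{mild solution} if:
\begin{enumerate}
\item[(i)] $F(x,\cdot)\in L^1_1$ for a.e.\ $x$, and
$Q^\pm(F,F)/(1+F)$ are integrable on bounded subsets of
$\Omega\times\R^3$;
\item[(ii)] on almost every characteristic, $F$ is locally absolutely
continuous up to the endpoints on $\partial\OO$, and
$\frac d{dt}F(x+tv,v)=Q(F,F)(x+tv,v)$.
\end{enumerate}
The traces of $F$ are its values at these endpoints. A mild solution
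satisfies the renormalized equation
$v\cdot\nabla_x\log(1+F)=Q(F,F)/(1+F)$ in distributions.

\begin{theorem}\label{thm:main}
Let $U\in\R^3$ be arbitrary, and let Assumption~\ref{ass} hold. Then there
is a mild solution of \eqref{eq:BE}, \eqref{eq:BC} such that
\begin{gather}
 \int_\Omega D(F)\,dx+\int_{\Gi}\Phi(F\mid M)\,d\lambda\le\HH,
 \label{eq:main-entropy}\\
 \int_{\Omega\cap B_R}\int|v|^2F\,dv\,dx\le CR^3+CR(\HH+\HH^2)
 \qquad(R>0).\label{eq:main-energy}
\end{gather}
It attains the free stream in the sense that
\begin{equation}\label{eq:main-far}
 \int_\Omega\min\bigl\{1,\norm{F(x,\cdot)-M}_{L^1_1}\bigr\}^6\,dx
 \le C(\HH+\HH^3).
\end{equation}
\end{theorem}

Estimate \eqref{eq:main-far} is the kinetic counterpart of the condition
$u-u_\infty\in L^6$ satisfied by Leray's solutions. Since
$\av v^2F\le C(\Phi(F\mid M)+\sqrt M)$, it follows from
\eqref{eq:main-entropy} that the force on the body and the energy
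transferred to it are finite.

The second result allows reflection. Given a measurable wall temperature
$T_w(x)$, bounded above and below by positive constants, set
\[
 \mu_w(x,v)=\frac{e^{-|v|^2/(2T_w)}}{2\pi T_w^2},\qquad
 J_F(x)=\int_{v\cdot\nn<0}F\,|v\cdot\nn|\,dv.
\]

\begin{theorem}\label{thm:reflect}
Let $U\in\R^3$ and $0\le\alpha<1$. Suppose that Assumption~\ref{ass} holds
and that $\OO$ is convex. Then there is a mild solution of \eqref{eq:BE}
with
\begin{equation}\label{eq:BC2}
 F=F_w+\alpha\,\mu_wJ_F\quad\text{on }\Ge.
\end{equation}
It satisfies \eqref{eq:main-entropy}--\eqref{eq:main-far} with $\HH$
replaced by a finite constant depending on the data.
\end{theorem}

\begin{remark}[Scope]
The perfectly reflecting case $\alpha=1$ is not covered. By
\eqref{eq:main-far}, the density $\int F\,dv$ is bounded outside a set of
finite measure. It is finite almost everywhere, but we do not prove that
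it is locally integrable in $x$, since \eqref{eq:main-energy} degenerates
at $v=0$. We make no claim about uniqueness or about the local
conservation laws.
\end{remark}

Three classical results will be used.

\smallskip
\noindent\emph{Velocity averaging} \cite{GLPS88}. If $g_j$ and
$v\cdot\nabla_xg_j$ are bounded and uniformly integrable on compact
subsets of $O\times\R^3$, then $\int g_j\psi\,dv$ is relatively compact in
$L^1_{\rm loc}(O)$ for each $\psi\in C_c(\R^3)$.

\smallskip
\noindent\emph{Compactness of the gain term} \cite{Li94,BD98}. One has
$\norm{\nabla_vQ^+(f,f)}_{L^2}\le C\norm{\av v^2f}_{L^2}^2$. The bilinear
operator $Q^+$ is also bounded from $L^1_1\times L^1_1$ to $L^1$. Replacing
$f_j$ by $\min\{f_j,k\}\one_{B_k}$ and using Rellich's theorem, we obtain
\begin{equation}\label{eq:gain}
 0\le f_j\rightharpoonup f\text{ weakly in }L^1_1
 \quad\Longrightarrow\quad
 Q^+(f_j,f_j)\to Q^+(f,f)\text{ in }L^1.
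\end{equation}

\smallskip
\noindent\emph{Linearized coercivity} \cite[Chapter 7]{CIP94}. Let $\mu$ be
a Maxwellian, and let $g\in L^2(\av v\mu\,dv)$ be orthogonal in $L^2(\mu)$
to $\phi=(1,v,|v|^2)$. Then
\begin{equation}\label{eq:gap}
 \iiint|w|\,\mu\mu_*(g'+g_*'-g-g_*)^2\ge c\int\av v\,g^2\mu\,dv.
\end{equation}
By scaling and Galilean invariance, $c$ is uniform for $\mu$ near $M$.

\section{A stationary transport estimate}\label{sec:transport}

We recall Serre's inequality \cite{Se18,Se19}. Let $\mathsf P$ be an
integrable, compactly supported field of symmetric nonnegative matrices on
$\R^3$ whose row-wise divergence is a finite measure. Then
\begin{equation}\label{eq:serre}
 \int_{\R^3}(\det\mathsf P)^{1/2}\,dx
 \le C_S\norm{\operatorname{div}\mathsf P}_{\mathcal M}^{3/2},
\end{equation}
where $C_S$ is an absolute constant and the norm is the total variation.

\begin{lemma}[Transport inequality]\label{lem:transport}
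Let $O$ be a bounded Lipschitz open set with outer normal $\nn_O$. Let
$G\ge0$ be absolutely continuous on almost every characteristic of $O$,
with $\av v^6(G+|v\cdot\nabla_xG|)$ bounded. Set
$\mathsf P=\int v\otimes v\,G\,dv$ and
\[
 X=\int_O\Bigl|\int v\,(v\cdot\nabla_xG)\,dv\Bigr|\,dx
   +\int_{\partial O}\int|v|\,G\,|v\cdot\nn_O|\,dv\,dS.
\]
Then
\[
 \int_O(\det\mathsf P)^{1/2}\,dx\le C_SX^{3/2},\qquad
 \int_{O\cap B_R}\int|v|^2G\,dv\,dx\le3RX.
\]
\end{lemma}

\begin{proof}
For a bounded Lipschitz vector field $\varphi$, Green's formula gives
\[
 \int_O\mathsf P:\nabla\varphi\,dx
 =-\int_O\varphi\cdot\int v\,(v\cdot\nabla_xG)\,dv\,dx
  +\int_{\partial O}\int(\varphi\cdot v)\,G\,(v\cdot\nn_O)\,dv\,dS.
\]
The right side is at most $X\norm\varphi_\infty$ in absolute value. Hence
the extension of $\mathsf P$ by zero has divergence of total variation at
most $X$, and \eqref{eq:serre} applies. For the second bound, take
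$\varphi=\max\{-R,\min\{x_i,R\}\}e_i$ and sum over $i=1,2,3$.
\end{proof}

\begin{remark}
In the first term of $X$, the absolute value stands outside the velocity
integral. This will let us use conservation of momentum where the gas is
dense.
\end{remark}

\section{Control of the distance to the free stream}\label{sec:control}

In this section $f=f(v)\ge0$ belongs to $L^1_2$ and $D=D(f)<\infty$. We
abbreviate $Q^\pm(f,f)$ and $\Psi(f'f_*',ff_*)$ to $Q^\pm$ and $\Psi$. Let
\[
 q(v)=\iint|w|\,|f'f_*'-ff_*|\,d\sigma\,dv_*,\qquad
 \Lambda=\Lambda(f)=\min_{|e|=1}\int(v\cdot e)^2f\,dv.
\]
Then $|Q|\le q\le Q^++Q^-$, and
\begin{equation}\label{eq:q}
 q^2\le\tfrac12(Q^++Q^-)\dd,\qquad q\le\dd+(2Q^-\dd)^{1/2}.
\end{equation}
The first bound is the source estimate of \cite[Lemma 5.1]{Lee26}. It
follows from $\Psi(a,b)\ge2(a-b)^2/(a+b)$ and Cauchy--Schwarz. For the
second, note that $|a-b|\le\Psi(a,b)$ if $a\ge3b$, while
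$(a-b)^2\le2b\,\Psi(a,b)$ otherwise.

We also need the inequality of DiPerna and Lions,
\begin{equation}\label{eq:K}
 a\le Kb+\frac{\Psi(a,b)}{\log K},\qquad a,b\ge0,\quad K>1,
\end{equation}
and a geometric fact. For fixed $v,v_*$ and a unit vector $e$, each of
$v'\cdot e$ and $v_*'\cdot e$ is uniformly distributed on an interval of
length $|w|$. Hence, for all $a,b\in\R$,
\begin{equation}\label{eq:arch}
 \sigma\bigl\{|v'\cdot e-a|\ge|w|/8,\ |v_*'\cdot e-b|\ge|w|/8\bigr\}
 \ge\tfrac12.
\end{equation}

Put $N=\sqrt M$. Then $N\ge3M$ and $N'N_*'=NN_*$. The following estimates
are proved in Appendix~\ref{sec:aux}.

\begin{proposition}\label{prop:aux}
\begin{enumerate}
\item[(a)] Let $0\le\chi(v)\le1$, $K\ge2$, and
$\delta\ge\norm{\chi f}_{L^1}+\norm{\chi f}_{L^3}$. Then
\[
 \int\chi\,(Q^++Q^-)\,dv
 \le\frac{CD}{\log K}+CK^2(\delta+\sqrt\delta)(1+\Lambda)^{5/4}.
\]
\item[(b)] For $V\ge0$,
\[
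 \int_{\{|v|\ge V,\ f\le N\}}\av v\,q\,dv
 \le CD+Ce^{-cV^2}\sqrt D\,(1+\Lambda)^{5/8}.
\]
\item[(c)] For each $R\ge1$, the functions $f$ with
\[
 D+\Lambda\le R,\qquad|\{v\in B_R:f\ge1/R\}|\ge1/R
\]
form a relatively weakly compact subset of $L^1_1$.
\end{enumerate}
\end{proposition}

We now define
\begin{equation}\label{eq:gamma}
 \gamma(s,v)=M^2\min\{|s/M-1|,1\}^4+(s-N)_+,\qquad s\ge0.
\end{equation}
We omit the argument $v$, and write
\[
 \gamma'(s)=4M(s/M-1)^3\one_{s<2M}+\one_{s>N}
\]
for the derivative in $s$. With $u=f/M-1$, set
\[
 W(f)=\Bigl(\det\int v\otimes v\,\gamma(f)\,dv\Bigr)^{1/2},\qquad
 Y(f)=\int M^2\min\{|u|,1\}^6\,dv.
\]
Considering the smallest eigenvalue, we find a unit vector $e$ such that
\begin{equation}\label{eq:eigen}
 \int(v\cdot e)^2\gamma(f)\,dv\le W^{2/3},\qquad\text{and hence}\qquad
 \Lambda\le C+W^{2/3}.
\end{equation}

\begin{lemma}\label{lem:near}
There is $\eta_0\in(0,1/3)$ with the following property. If
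$D+W\le\eta_0$, then $\norm{f-M}_{L^1_1}\le1/4$, and there is a Maxwellian
$M_z=Me^{z\cdot\phi}$, $z\in\R^5$, such that
\begin{equation}\label{eq:Mz}
 |M_z-M|\le C|z|M^{3/4},\qquad M_z\le N/2,
\end{equation}
and such that $\hh=(\sqrt f-\sqrt{M_z})^2$ satisfies
\begin{equation}\label{eq:near}
 \int\av v\,\hh\,dv\le CD,\qquad|z|^6\le C(D+W).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $D(f_j)+W(f_j)\to0$. By \eqref{eq:eigen}, $\Lambda(f_j)$ is
bounded. Also $f_j\to M$ in measure on bounded sets, since a thin slab
meets a fixed ball in a set of small measure.
Proposition~\ref{prop:aux}(c) and Vitali's theorem give $f_j\to M$ in
$L^1_1$. Thus, for any fixed $\eta\in(0,1/4]$, a small choice of $\eta_0$
ensures that $\norm{f-M}_{L^1_1}\le\eta$.

Fix $z_1>0$ so small that \eqref{eq:Mz} and \eqref{eq:gap} hold uniformly
for $|z|\le z_1$, together with
\begin{equation}\label{eq:nondeg}
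 \begin{gathered}
 \norm{\sqrt{M_z}-\sqrt M}_{L^2}\ge c|z|,\\
 \int_{B_1}(v\cdot e)^2M^2\min\{|M_z/M-1|,1\}^4\,dv\ge c|z|^4
 \qquad(|e|=1).
 \end{gathered}
\end{equation}
This is possible because the components of $\phi$ are linearly independent
on $B_1$. Choose $z$ to minimize $\norm{\sqrt f-\sqrt{M_z}}_{L^2}$ over
$|z|\le z_1$. Since $(\sqrt f-\sqrt M)^2\le|f-M|$, we have
$|z|\le C\sqrt\eta$. For small $\eta$ the minimum is interior. Therefore
$g=\sqrt{f/M_z}-1$ is orthogonal to $\phi$ in $L^2(M_z)$. Moreover
\[
 a^2:=\int\av v\,g^2M_z\,dv=\int\av v\,\hh\,dv\le C\eta.
\]
The inequality $\Psi(s,t)\ge4(\sqrt s-\sqrt t)^2$ gives
\[
 D\ge\iiint|w|\,M_zM_{z*}
 \bigl(g'+g_*'-g-g_*+g'g_*'-gg_*\bigr)^2.
\]
Since $|w|\le\av v\av{v_*}$, each of $g'g_*'$ and $gg_*$ has norm at most
$a^2$ in $L^2(|w|M_zM_{z*})$. By \eqref{eq:gap}, $\sqrt D\ge ca-2a^2$. This
proves the first bound in \eqref{eq:near} when $\eta$ is small.

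Next, $|f-M_z|\le\hh+2\sqrt{\hh M_z}$, so that
$\min\{|f-M_z|,M\}\le C\sqrt\hh$. Consequently,
\begin{equation}\label{eq:micro}
 \int M^2\min\{|f-M_z|/M,1\}^2\,dv\le CD.
\end{equation}
Write $M_z/M-1=u-(f-M_z)/M$ in \eqref{eq:nondeg}, with $e$ as in
\eqref{eq:eigen}. We obtain $|z|^4\le C(W^{2/3}+D)$, which gives the second
bound because $D\le1$.
\end{proof}

The next lemma bounds the momentum carried across the level $f=N$. A
linear bound is needed, because $D$ will only be integrable in $x$.

\begin{lemma}\label{lem:exchange}
If $D+W\le\eta_0$ and $E=\{f>N\}$, then $|\int_Ev\,Q\,dv|\le CD$.
\end{lemma}

\begin{proof}
We may assume $D>0$. On $E$ we have $f\ge2M_z$, hence $f\le C\hh$. Thus
\begin{equation}\label{eq:E1}
 \int_E\av vf\,dv\le CD.
\end{equation}
Let $V=C_1\sqrt{\log(1/D)}$, with $C_1$ so large that the factor
$e^{-cV^2}$ in Proposition~\ref{prop:aux}(b) is at most $\sqrt D$. Note
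that $e^{2V}D\le C$. Put $\kappa(v)=\min\{|v|,V\}$. We first improve
\eqref{eq:E1} to
\begin{equation}\label{eq:E2}
 \int_E\av v\,\kappa f\,dv\le CD.
\end{equation}

Fix $R_1\ge1$ with $\int_{B_{R_1}}M\ge3/4$, so that
$\int_{B_{R_1}}f\ge1/2$. The part $|v|\le2R_1$ of \eqref{eq:E2} is covered
by \eqref{eq:E1}. For $|v|>2R_1$ and $v_*\in B_{R_1}$ we have
$|w|\ge|v|/2$. By \eqref{eq:arch}, the set $\Sigma$ of those $\sigma$ for
which $|v'|,|v_*'|\ge|v|/16$ has measure at least $1/2$. Apply
\eqref{eq:K} with $K=e^{\kappa(v)}$, and use $f\le2M_z+2\hh$:
\[
 \kappa ff_*\le\Psi+4e^{2\kappa}
 \bigl(M_zM_{z*}+\hh'M_{z*}'+M_z'\hh_*'+\hh'\hh_*'\bigr).
\]
Since $M_z\le CM^{3/4}$, for $v\in E$ and $\sigma\in\Sigma$ we have
\[
 e^{2\kappa}M_z\le CN\le Cf,\qquad e^{2\kappa}M_z'\le CN',\qquad
 e^{2\kappa}M_{z*}'\le CN_*'.
\]
Multiply by $|w|$ and integrate over $v\in E\setminus B_{2R_1}$,
$v_*\in B_{R_1}$, and $\sigma\in\Sigma$. The pre/post-collisional change of
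variables gives
\[
 \int_{E\setminus B_{2R_1}}\av v\,\kappa f
 \le C\Bigl(D+\int_E\av vf+\int\av v\,\hh
 +e^{2V}\Bigl(\int\av v\,\hh\Bigr)^2\Bigr)\le CD.
\]
This proves \eqref{eq:E2}.

Let $\psi=v\one_{E^c}$. Conservation of momentum gives
$\int_EvQ=-\int\psi Q$. The expression $\psi+\psi_*-\psi'-\psi_*'$ vanishes
outside the set $\mathcal A$ of collisions in which at least one of the
four velocities lies in $E$. By symmetry,
\[
 \Bigl|\int\psi Q\Bigr|
 \le\iiint_{\mathcal A}|w|\,|f'f_*'-ff_*|\,|v|\one_{E^c}(v).
\]
The part $|v|\ge V$ is at most $CD$ by Proposition~\ref{prop:aux}(b), since
$\Lambda\le C$. On the remaining part we bound $|v|$ by
\[
 \omega=\min\{(|v|^2+|v_*|^2)^{1/2},V\}\le\kappa+\kappa_*,
\]
which is invariant under the collision symmetries. That part is thus at
most $2\iiint_{\mathcal A}|w|\,\omega ff_*$. If $v,v_*\notin E$, then
$ff_*\le N'N_*'$. Hence, on $\mathcal A$,
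\[
 ff_*\le ff_*\bigl(\one_E(v)+\one_E(v_*)\bigr)
 +f'N_*'\one_E(v')+N'f_*'\one_E(v_*').
\]
It follows that
\[
 \iiint_{\mathcal A}|w|\,\omega ff_*
 \le2\int_E\int\av v\av{v_*}(\kappa+\kappa_*)f\,(f_*+N_*)\,dv_*\,dv.
\]
Since $f\le N+f\one_E$, this is at most $CD$ by \eqref{eq:E1} and
\eqref{eq:E2}.
\end{proof}

\begin{proposition}\label{prop:local}
For every $f\ge0$ in $L^1_2$ with $D(f)<\infty$,
\begin{gather}
 Y+\min\{1,\norm{f-M}_{L^1_1}\}^6\le C(D+W),\label{eq:local1}\\
 \Bigl|\int v\,\gamma'(f)\,Q\,dv\Bigr|\le C\bigl(D+\sqrt{DW}\bigr).
 \label{eq:local2}
\end{gather}
\end{proposition}

\begin{proof}
Suppose first that $D+W>\eta_0$. Then \eqref{eq:local1} holds because its
left side is bounded. By \eqref{eq:eigen},
$(1+\Lambda)^{5/4}\le C(D+W)$. Conservation of momentum allows us to
replace $\gamma'(f)$ by $\gamma'(f)-1$, which is bounded and vanishes on
$\{f>N\}$. Proposition~\ref{prop:aux}(b) with $V=0$ then gives
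\eqref{eq:local2}.

Now let $D+W\le\eta_0$. From \eqref{eq:Mz}, \eqref{eq:near}, and
\eqref{eq:micro} we get
\[
 Y\le C(|z|^6+D),\qquad\norm{f-M}_{L^1_1}\le C(|z|+\sqrt D),
\]
and \eqref{eq:local1} follows. The term $\one_{f>N}$ in $\gamma'(f)$ is
handled by Lemma~\ref{lem:exchange}. On $\{f<2M\}$ we have $|u|\le1$ and
$Q^-\le C\av vM$. The second bound in \eqref{eq:q} therefore gives
\[
 \int_{\{f<2M\}}|v|\,M|u|^3q\,dv
 \le CD+C\sqrt D\Bigl(\int_{\{f<2M\}}\av v^3M^3u^6\,dv\Bigr)^{1/2}
 \le C\bigl(D+\sqrt{DY}\bigr).
\]
Combining this with \eqref{eq:local1} proves \eqref{eq:local2}.
\end{proof}

\section{The Boltzmann equation in the exterior domain}
\label{sec:boltzmann}

\subsection{Approximate solutions and entropy balance}

Let $n\ge2$ be so large that $\overline\OO\subset B_n$, and put
$\Omega_n=\Omega\cap B_n$. We consider
\begin{equation}\label{eq:approx}
 \tfrac1n(F_n-M)+v\cdot\nabla_xF_n=Q(f_n,f_n),\qquad
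 f_n=\min\{F_n,nN\},
\end{equation}
in $\Omega_n\times\R^3$. We prescribe $F_n=M$ for velocities entering
through $\partial B_n$, and $F_n=b_n$ on $\Ge$, where $M/n\le b_n\le nN$.

\begin{lemma}\label{lem:approx}
This problem has a solution, absolutely continuous on almost every
characteristic, with $c_nM/\av v\le F_n\le C_n\av vN$.
\end{lemma}

\begin{proof}
Given $F\ge0$, put $f=\min\{F,nN\}$. Let $G=\mathcal SF$ solve
\[
 \tfrac1n(G-M)+v\cdot\nabla_xG+\nu[f]\min\{G,nN\}=Q^+(f,f)
\]
with the prescribed incoming values. On each characteristic this is a
scalar ordinary differential equation with Lipschitz nonlinearity. We have
$\nu[f]\le n\nu[N]\le Cn\av v$ and $Q^+(f,f)\le n^2\nu[N]N$. By comparison,
\[
 c_nM/\av v\le G\le C_n\av vN,\qquad
 |v\cdot\nabla_xG|\le C_n'\av vN,
\]
with constants independent of $F$. The nonnegative functions satisfying
the two upper bounds form a closed convex set
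$\mathcal K\subset L^1(\Omega_n\times\R^3)$, which $\mathcal S$ maps into
itself. For two inputs,
\begin{equation}\label{eq:stability}
 \bigl(\tfrac1n+v\cdot\nabla_x\bigr)|G_1-G_2|
 \le|Q^+(f_1,f_1)-Q^+(f_2,f_2)|+nN\,|\nu[f_1]-\nu[f_2]|.
\end{equation}
Integrating shows that $\mathcal S$ is continuous.

Given a sequence in $\mathcal K$, velocity averaging yields a subsequence
along which the truncations $f_j(x,\cdot)\le nN$ converge weakly in $L^1_1$
for a.e.\ $x$. By \eqref{eq:gain} and dominated convergence,
$Q^+(f_j,f_j)$ and $N\nu[f_j]$ converge in $L^1(\Omega_n\times\R^3)$. By
\eqref{eq:stability}, the images converge in $L^1$. Schauder's theorem
gives a fixed point.
\end{proof}

The entropy adapted to \eqref{eq:approx} is
\[
 h_n(s)=\int_M^s\log\frac{\min\{t,nN\}}M\,dt.
\]
It is convex and nonnegative, and it increases to $\Phi(s\mid M)$ as
$n\to\infty$.

\begin{lemma}\label{lem:uniform}
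Let $\HH_n=\int_{\Ge}h_n(b_n)\,d\lambda$. Then
\begin{gather}
 \int_{\Omega_n}D(f_n)\,dx+\int_{\Gi}h_n(F_n)\,d\lambda\le\HH_n,
 \label{eq:u1}\\
 \int_{\Omega_n}\bigl(D(f_n)+W(f_n)\bigr)\,dx\le C(\HH_n+\HH_n^3),
 \label{eq:u2}\\
 \int_{\Omega_n\cap B_R}\int|v|^2F_n\,dv\,dx\le CR^3+CR(\HH_n+\HH_n^2).
 \label{eq:u3}
\end{gather}
\end{lemma}

\begin{proof}
Multiply \eqref{eq:approx} by $h_n'(F_n)=\log(f_n/M)$, which is bounded by
$C_n\av v^2$. The $H$-theorem for $f_n$ and Green's formula give
\begin{equation}\label{eq:balance}
 \frac1n\iint(F_n-M)h_n'(F_n)+\int_{\Omega_n}D(f_n)
 +\int_{\rm out}h_n(F_n)\,|v\cdot\nn_{\Omega_n}|=\HH_n.
\end{equation}
The last integral is over all velocities leaving $\Omega_n$. The three
terms on the left are nonnegative, so \eqref{eq:u1} holds.

Both $\gamma'(s)$ and $h_n'(s)$ have the sign of $s-M$, and
\begin{equation}\label{eq:compare}
 |v|\,|\gamma'(s)|\le C|h_n'(s)|,\qquad|v|\,\gamma(s)\le Ch_n(s).
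\end{equation}
For $s<2M$, the first bound follows from $|s/M-1|\le2|\log(s/M)|$. For
$s>N$ it follows from $\log(N/M)\ge c\av v$. The second bound follows by
integration from $s=M$.

Apply Lemma~\ref{lem:transport} to $G=\gamma(F_n)$ in $\Omega_n$. Since
$n\ge2$, we have $\gamma'(F_n)=\gamma'(f_n)$, and so
\[
 v\cdot\nabla_xG=\gamma'(f_n)Q(f_n,f_n)-\tfrac1n(F_n-M)\gamma'(F_n).
\]
By \eqref{eq:balance} and \eqref{eq:compare}, the last term and the
boundary terms contribute at most $C\HH_n$ to $X$. Moreover
$\gamma(f_n)\le G$, so $\int W(f_n)\le C_SX^{3/2}$. Now \eqref{eq:local2}
and Cauchy--Schwarz give
\[
 X\le C\HH_n+C\HH_n^{1/2}\Bigl(\int_{\Omega_n}W(f_n)\Bigr)^{1/2}
 \le C\HH_n+C\HH_n^{1/2}X^{3/4}.
\]
As $X$ is finite, $X\le C(\HH_n+\HH_n^2)$. This proves \eqref{eq:u2}. It
also proves \eqref{eq:u3}, by the second bound in
Lemma~\ref{lem:transport} and $F_n\le N+G$.
\end{proof}

\subsection{Compactness}

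Throughout this subsection we assume $\sup_n\HH_n<\infty$. Constants may
depend on this bound, and we pass to subsequences without relabeling. A
statement is called local if it holds on each bounded subset of $\Omega$
or of $\Omega\times\R^3$; such sets may touch the obstacle.

Write $D_n=D(f_n)$, $\Lambda_n=\Lambda(f_n)$, and
\[
 g_n=\log(1+F_n),\qquad S_n^\pm=\frac{Q^\pm(f_n,f_n)}{1+F_n}.
\]
Then
\begin{equation}\label{eq:log}
 S_n:=v\cdot\nabla_xg_n=S_n^+-S_n^-+r_n,\qquad|r_n|\le1/n.
\end{equation}
By \eqref{eq:eigen} and \eqref{eq:u2}, $\Lambda_n$ is locally bounded in
$L^{3/2}$.

\begin{lemma}\label{lem:collision}
The functions $S_n^\pm$ are locally bounded in $L^1$ and locally uniformly
integrable. There is $F\ge0$, with $F(x,\cdot)\in L^1_1$ for a.e.\ $x$,
such that
\[
 e_n^+=S_n^+-\frac{Q^+(F,F)}{1+F_n},\qquad
 e_n^-=S_n^--\frac{\nu[F]F_n}{1+F_n}
\]
tend to zero locally in measure. Here $F$ is the increasing limit, as
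$k\to\infty$, of the weak-$*$ limits $F^k$ of $\min\{F_n,k\}$.
\end{lemma}

\begin{proof}
Let $A\subset(\Omega\cap B_R)\times B_R$ have sections $A_x$. Apply
Proposition~\ref{prop:aux}(a) at each $x$, with $\chi=\one_A/(1+F_n)$ and
$\delta(x)=|A_x|+|A_x|^{1/3}$. H\"older's inequality gives
\[
 \iint_A(S_n^++S_n^-)\le\frac C{\log K}
 +C_RK^2\norm{\delta+\sqrt\delta}_{L^6_x}.
\]
Since $\delta\le C_R$, the last norm is bounded and tends to zero with
$|A|$. This proves the first assertion.

It follows that $v\cdot\nabla_x\min\{F_n,k\}$ is locally uniformly
integrable for each $k\in\mathbb N$. On a bounded velocity set,
$\min\{F_n,k\}=\min\{f_n,k\}$ for large $n$. We apply velocity averaging to
countably many test functions and use a diagonal argument. For a.e.\ $x$
and every $k$, this gives
\begin{equation}\label{eq:weakk}
 \min\{f_n(x,\cdot),k\}\rightharpoonup F^k(x,\cdot)
 \quad\text{weakly-$*$ in }L^\infty_v.
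\end{equation}
Put $F=\lim_kF^k$. Fix such an $x$, and consider any subsequence along
which $D_n(x)+\Lambda_n(x)$ is bounded. There are two cases.

If $F^1(x,\cdot)\not\equiv0$, then for large $n$ the functions
$f_n(x,\cdot)$ satisfy the hypotheses of Proposition~\ref{prop:aux}(c) with
a fixed $R$. Together with \eqref{eq:weakk}, this shows that they converge
weakly in $L^1_1$ to $F(x,\cdot)$. Hence $\nu[f_n]\to\nu[F]$ pointwise and
locally boundedly, and $Q^+(f_n,f_n)\to Q^+(F,F)$ in $L^1_v$ by
\eqref{eq:gain}. Also
\[
 |e_n^-|\le|\nu[f_n]-\nu[F]|+\nu[F]\one_{f_n=nN},
\]
and the last set has measure tending to zero in each ball. Thus
$e_n^\pm(x,\cdot)\to0$ in $L^1_{\rm loc}$.

If $F^1(x,\cdot)\equiv0$, then $F(x,\cdot)\equiv0$ because $F^k\le kF^1$.
In this case $\min\{f_n,1\}\to0$ in $L^3_{\rm loc}$. Apply
Proposition~\ref{prop:aux}(a) with $\chi=\one_{B_R}/(1+F_n)$, and let first
$n\to\infty$ and then $K\to\infty$. Again $e_n^\pm=S_n^\pm\to0$ in
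$L^1_{\rm loc}$.

By Fatou's lemma such a subsequence exists for a.e.\ $x$, so
$F(x,\cdot)\in L^1_1$. We have also shown that, for all $L$ and $R$,
\[
 \one_{\{D_n+\Lambda_n\le L\}}\int_{B_R}|e_n^\pm|\,dv\to0
 \quad\text{for a.e.\ }x.
\]
The set $\{D_n+\Lambda_n>L\}\cap B_R$ has measure at most $C_R/L$.
Convergence in measure follows.
\end{proof}

\begin{lemma}\label{lem:strong}
Let $\mathcal U$ be the union of the characteristics of $\Omega$ which come
from infinity. If $b_n$ converges a.e.\ on $\Ge$ to a finite limit, we may
instead take $\mathcal U=\Omega\times\R^3$. On almost every characteristic
in $\mathcal U$, $F_n\to F$ locally uniformly up to the endpoints, and $F$
has property {\rm(ii)} of a mild solution. Moreover $Q^\pm(F,F)/(1+F)$ are
integrable on bounded subsets of $\mathcal U$.
\end{lemma}

\begin{proof}
The function $s\mapsto(Q^+(F,F)-\nu[F]s)/(1+s)$ is nonincreasing. Thus
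\eqref{eq:log} gives
\[
 v\cdot\nabla_x|g_n-g_m|\le\mathcal E_{n,m}
 :=\min\Bigl\{|S_n|+|S_m|,\
 \sum_{l=n,m}\bigl(|e_l^+|+|e_l^-|+1/l\bigr)\Bigr\}.
\]
By Lemma~\ref{lem:collision} and Vitali's theorem, $\mathcal E_{n,m}\to0$
locally in $L^1$ as $n,m\to\infty$.

Put $\omega_{n,m}=\min\{|g_n-g_m|,1\}$, and let
$A=\mathcal U\cap\{|x|\le R,\ \eta\le|v|\le R\}$. From $(x,v)\in A$,
integrate backward for a time $t\le T$, stopping if the obstacle is
reached. The contribution of the obstacle tends to zero by the assumption
on $b_n$ and bounded convergence. If the obstacle is not reached, we use
$|g_n-g_m|\le|F_n-M|+|F_m-M|$ at the point $(x-tv,v)$. Averaging over
$t\in(0,T)$ gives
\[
 \limsup_{n,m\to\infty}\iint_A\omega_{n,m}
 \le2\sup_n\frac1T\int_0^T\!\!\iint_Ap_n(x-tv,v)\,dx\,dv\,dt,
\]
where $p_n=\min\{|F_n-M|,1\}$ in $\Omega_n$ and $p_n=0$ elsewhere. By
\eqref{eq:local1} and \eqref{eq:u2},
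\[
 \iint_{|v|\le R}p_n^6\le C_R\int_{\Omega_n}Y(f_n)\,dx\le C_R.
\]
A particle of speed at least $\eta$ spends a time at most $2R/\eta$ in
$B_R$. By H\"older's inequality, the upper limit above is therefore at most
$C_R(T\eta)^{-1/6}$. Letting $T\to\infty$, we see that $g_n$ is locally
Cauchy in measure on $\mathcal U$.

By \eqref{eq:u3}, $F_n$ converges locally in measure to a finite function,
which must be $F$. We may assume convergence a.e. By
Lemma~\ref{lem:collision} and Vitali's theorem,
$S_n^\pm\to Q^\pm(F,F)/(1+F)$ in $L^1$ on bounded subsets of $\mathcal U$.
After a further extraction, Fubini's theorem gives the same convergence in
$L^1_{\rm loc}$ on the closure of almost every characteristic. On these
characteristics $g_n$ converges locally uniformly to an absolutely
continuous representative of $\log(1+F)$, whose derivative is
$Q(F,F)/(1+F)$. The chain rule gives (ii).
\end{proof}

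\subsection{Proof of the existence statement}

For $s\ge0$, write $[s]_n=\max\{M/n,\min\{s,nN\}\}$. This truncation moves
$s$ toward $M$, so $h_n([s]_n)\le h_n(s)\le\Phi(s\mid M)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $b_n=[F_w]_n$. Then $\HH_n\le\HH$ and $b_n\to F_w$ a.e. By
Lemmas~\ref{lem:collision} and~\ref{lem:strong}, with
$\mathcal U=\Omega\times\R^3$, the limit $F$ is a mild solution satisfying
\eqref{eq:BC}.

Both $F_n$ and $f_n$ converge to $F$ a.e., and the traces converge a.e.\ on
$\Gi$. The function $\Psi$ is lower semicontinuous, and $h_n\ge h_m$ for
$n\ge m$. Fatou's lemma turns \eqref{eq:u1} and \eqref{eq:u3} into
\eqref{eq:main-entropy} and \eqref{eq:main-energy}. In the same way,
\eqref{eq:local1} and \eqref{eq:u2} give \eqref{eq:main-far}.
\end{proof}

\section{Application to partially reflecting bodies}
\label{sec:application}

The estimates above depend on the boundary condition only through $\HH_n$.
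When a positive fraction of the incident flux is absorbed, the superlinear
growth of the entropy keeps this quantity bounded.

\begin{proof}[Proof of Theorem~\ref{thm:reflect}]
Constants may now depend on all the data. We solve \eqref{eq:approx} with
\[
 b_n=[F_w+\alpha\mu_wJ_{F_n}]_n.
\]
By convexity, every characteristic of $\Omega_n$ which ends on $\Gi$ starts
on $\partial B_n$. In the proof of Lemma~\ref{lem:approx}, we can therefore
define $G$ first on the characteristics starting on $\partial B_n$. This
determines $J_G$, and we use the data $[F_w+\alpha\mu_wJ_G]_n$ on the
remaining ones. Integrating \eqref{eq:stability} over the first family
controls the difference of two incident traces in $L^1(d\lambda)$. It
therefore controls the difference of the emitted data. The rest of that
proof is unchanged.

We next bound $\HH_n$. The tangent line of $h_n$ at $s=tM$ gives
\begin{equation}\label{eq:tangent}
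 h_n(s)\ge s\log t-tM,\qquad1\le t\le n.
\end{equation}
Fix $x\in\partial\OO$, and put $J=J_{F_n}(x)$ and
$t=\min\{n,\max\{1,J\}\}$. Then
\begin{equation}\label{eq:incident}
 \int_{v\cdot\nn<0}h_n(F_n)\,|v\cdot\nn|\,dv\ge J\log t-C(1+J).
\end{equation}
Let $\beta=(1+\alpha)/2$. By convexity,
\[
 h_n(b_n)\le(1-\beta)\,h_n\Bigl(\frac{F_w}{1-\beta}\Bigr)
 +\beta\,h_n\Bigl(\frac\alpha\beta\mu_wJ\Bigr).
\]
The first term is at most $C(\Phi(F_w\mid M)+M)$. For the second, we use
\[
 h_n(s)\le M+s\log_+\bigl(\min\{s,nN\}/M\bigr),\qquad
 \min\{\mu_wJ,nN\}\le Ct.
\]
Since $\mu_w$ has unit flux, this gives
\begin{equation}\label{eq:emitted}
 \int_{v\cdot\nn>0}\beta\,h_n\Bigl(\frac\alpha\beta\mu_wJ\Bigr)
 |v\cdot\nn|\,dv\le\alpha J\log t+C(1+J).
\end{equation}
Choose $J_0\ge1$ with $(\beta-\alpha)\log J_0\ge4C$, where $C$ is the
larger of the constants in \eqref{eq:incident} and \eqref{eq:emitted}, and
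let $n\ge J_0$. If $J\ge J_0$, the right side of \eqref{eq:emitted} is at
most $\beta$ times the right side of \eqref{eq:incident}. If $J<J_0$, it is
bounded by a constant. Integrating over $\partial\OO$ and using
\eqref{eq:u1}, we obtain
\[
 \HH_n\le C+\beta\int_{\Gi}h_n(F_n)\,d\lambda\le C+\beta\HH_n.
\]
Each $\HH_n$ is finite, so the sequence is bounded.

Apply Lemma~\ref{lem:strong} to the characteristics coming from infinity.
By convexity, this shows that the traces of $F_n$ converge a.e.\ on $\Gi$.
For $A\subset\Gi$ and $1<t\le n$, \eqref{eq:tangent} gives
\[
 \int_AF_n\,d\lambda\le\frac1{\log t}\Bigl(C+t\int_AM\,d\lambda\Bigr).
\]
The traces are thus uniformly integrable and tight, and they converge in
$L^1(d\lambda)$. Along a subsequence, $J_{F_n}\to J_F$ a.e.\ on
$\partial\OO$, and so $b_n\to F_w+\alpha\mu_wJ_F$ a.e. We may now apply
Lemma~\ref{lem:strong} on all of $\Omega\times\R^3$, and conclude as in the
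proof of Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Auxiliary estimates for the collision rate}\label{sec:aux}

We prove Proposition~\ref{prop:aux}. Let $\rho=\int f\,dv$, which we may
assume positive. No upper bound on $\rho$ is available in parts (a) and
(b). The first lemma says that collisions much faster than
$\sqrt{\Lambda/\rho}$ are either rare or paid for by the dissipation. For
$r>0$, define
\[
 I_k=\iint|w|\min\{|w|/r,1\}^kff_*\,dv\,dv_*.
\]

\begin{lemma}\label{lem:rate}
There is an absolute constant $C_*$ with the following property. Let
$K>1$ and $\vartheta=C_*K(1+\Lambda)/(\rho r^2)$. Then
\begin{equation}\label{eq:I1}
 I_1\le\frac{8D}{\log K}+\vartheta\rho^2r.
\end{equation}
If $\vartheta\le1$, then also
\begin{equation}\label{eq:I9}
 I_9\le\frac{40D}{\log K}+\vartheta^5\rho^2r.
\end{equation}
\end{lemma}

\begin{proof}
Let $e$ realize the minimum defining $\Lambda$. Fix $v_0\in\R^3$ and
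$1\le k\le9$. By \eqref{eq:arch}, the set of $\sigma$ on which
$|v'\cdot e|\ge|w|/8$ and $|v_*'-v_0|\ge|w|/8$ has measure at least $1/2$.
Integrate \eqref{eq:K} over this set, and exchange pre- and
post-collisional velocities. This gives
\[
 I_k\le\frac{8D}{\log K}+2K\iint|w|\min\{|w|/r,1\}^kff_*\,
 \one_{|v\cdot e|\ge|w|/8}\,\one_{|v_*-v_0|\ge|w|/8}.
\]
On the support of the last integrand,
\[
 |w|\min\{|w|/r,1\}^k
 \le\frac{64(v\cdot e)^2}r\min\{|w|/r,1\}^{k-1}
 \le\frac{C(v\cdot e)^2}r\min\{|v_*-v_0|/r,1\}^{k-1}.
\]
Now average over $v_0$ with the probability density $f/\rho$:
\[
 I_k\le\frac{8D}{\log K}+\vartheta r\iint\min\{|w|/r,1\}^{k-1}ff_*.
\]
For $k=1$ this is \eqref{eq:I1}. For $k\ge3$ the last term is at most
$\vartheta I_{k-2}$. Iterating over $k=3,5,7,9$ proves \eqref{eq:I9}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:aux}]
(a) We may assume $\delta>0$. Write the left side as
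$\iiint\chi(v)|w|(f'f_*'+ff_*)$. The region $|w|\ge r$ contributes at most
$2I_9$. In the region $|w|<r$, apply \eqref{eq:K} to $f'f_*'$ and use
\[
 \int_{|v-v_*|<r}\chi f\,dv\le C\delta\min\{1,r^2\}.
\]
We obtain
\begin{equation}\label{eq:split}
 \int\chi\,(Q^++Q^-)\le2I_9+\frac{4D}{\log K}
 +CK\delta\,\rho\min\{r,r^3\}.
\end{equation}
Put $L=1+\Lambda$ and $\tau=C_*K(1+\delta^{-1/2})$. Choose $r$ so that
\[
 \rho\min\{r,r^3\}=S:=\tau L^{5/4}.
\]
Then $\vartheta=C_*KLS^{-1}\min\{r,1/r\}\le1$. Also $\rho^2r$ equals
$S^2r^{-5}$ if $r\le1$, and $S^2r^{-1}$ if $r\ge1$. In both cases,
\[
 \vartheta^5\rho^2r\le(C_*KL)^5S^{-3}=(C_*K)^5\tau^{-3}L^{5/4}
 \le CK^2\sqrt\delta\,L^{5/4}.
\]
The last term of \eqref{eq:split} is $CK^2(\delta+\sqrt\delta)L^{5/4}$.
Together with \eqref{eq:I9}, this proves (a).

(b) For $k\ge0$, let
\[
 A_k=\{2^k\le\av v<2^{k+1},\ |v|\ge V,\ f\le N\},\qquad
 a_k=\int_{A_k}(Q^++Q^-).
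\]
For $\chi=\one_{A_k}$ we can take $\delta=Ce^{-c_14^k}$ with some $c_1>0$.
Part (a), with $\log K=1+c_14^k/8$, gives
\[
 a_k\le C4^{-k}D+Ce^{-c_14^k/4}L^{5/4}.
\]
By \eqref{eq:q}, $\int_{A_k}q\le\min\{a_k,(2Da_k)^{1/2}\}$. We use the
first entry of the minimum when the first term in the bound for $a_k$
dominates, and the second entry otherwise. This gives
\[
 \int_{A_k}q\le C4^{-k}D+Ce^{-c_14^k/8}\sqrt D\,L^{5/8}.
\]
Multiply by $2^{k+1}$ and sum over those $k$ for which $2^{k+1}\ge V$.

(c) Constants now depend on $R$. Let $G=\{v\in B_R:f\ge1/R\}$. Since
$|G|\ge1/R$, we have $\nu[\one_G](v)\ge c\av v$. Part (a) with
$\chi=\one_G/(Rf)$ and $K=2$ gives
\[
 c\int\av vf\le\int f\,\nu[\one_G]=\int_G\nu[f]=R\int\chi\,Q^-\le C.
\]
In particular $\rho\le C$. For $r\ge R$, restrict $I_1$ to $|v|\ge2r$ and
$v_*\in G$. By \eqref{eq:I1},
\[
 \int_{|v|\ge2r}\av vf\le C\Bigl(\frac1{\log K}+\frac Kr\Bigr)
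 \qquad(K>1).
\]
The family is therefore bounded and tight in $L^1_1$.

It remains to prove uniform integrability. Let $H=\{f>\ell\}$, so that
$|H|\le C/\ell$. Fix $v$, and consider the measure
$|w|\one_G(v_*)\,d\sigma\,dv_*$, whose total mass is at least $c\av v$. In
Carleman's representation, $v_*$ ranges over the plane through $v'$
orthogonal to $v'-v$, and
\[
 |w|\,d\sigma\,dv_*=\frac{dv'\,dA(v_*)}{\pi|v'-v|}.
\]
Each plane meets $G$ in a set of area at most $\pi R^2$. Hence the set on
which $v'\in H$ has measure at most
\[
 R^2\int_H\frac{dv'}{|v'-v|}\le C|H|^{2/3}.
\]
The same holds for $v_*'$, by the symmetry $\sigma\mapsto-\sigma$. Fix
$\ell$ so large that these two sets carry at most half of the total mass,
for every $v$. On their complement, $f'f_*'\le\ell^2$ and
$ff_*\ge f(v)/R$. If $f(v)\ge s\ge2R\ell^2$, it follows that
\[
 \dd(v)\ge c\av vf(v)\log\frac s{R\ell^2}.
\]
Thus $\int_{\{f\ge s\}}\av vf\le C/\log(s/(R\ell^2))$, and the
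Dunford--Pettis theorem completes the proof.
\end{proof}

\end{document}
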